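\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Self-similar blowup for the 4D energy-critical NLS]{On self-similar blowup for the 4D energy-critical nonlinear Schr\"odinger equation with combined terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the focusing energy-critical Schr\"odinger equation in four space dimensions has a smooth self-similar blowup profile. Such profiles were known to exist near the mass-critical exponent and, with computer assistance, for particular energy-subcritical equations. We reduce the problem to the sign change of a function of one variable, and establish this sign change by an argument that can be checked by hand. We then construct $H^1$ solutions which blow up with this profile at any finite set of points and have any prescribed energy, with or without an energy-subcritical perturbation. Their kinetic energy diverges like $|\log(T-t)|$. In particular, self-similar collapse occurs in the blowup region below the ground state energy for the equation with combined terms.
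\end{abstract}

\maketitle

\section{Introduction}

We study the formation of singularities for the equation
\begin{equation}\label{CNLS}
i\pa_tu+\Delta u=-|u|^2u+\gamma|u|^pu,\qquad (t,x)\in\R\times\R^4,\tag{CNLS}
\end{equation}
where $\gamma\in\R$ and $1\le p<2$. Its $H^1$ solutions conserve the mass $\int|u|^2dx$ and the energy
\[
E(u)=\int_{\R^4}\Big[\frac12|\nabla u|^2-\frac14|u|^4+\frac{\gamma}{p+2}|u|^{p+2}\Big]dx .
\]
For $\gamma=0$ it is the focusing energy-critical equation
\begin{equation}\label{NLS}
i\pa_tu+\Delta u=-|u|^2u,\tag{NLS}
\end{equation}
whose ground state is $W=(1+|x|^2/8)^{-1}$.

For the energy-critical equation, Kenig and Merle \cite{KM} found the dichotomy between scattering and blowup for radial data below the ground state energy. The radial assumption was removed from the scattering part by Killip and Visan \cite{KV} in dimensions $d\ge5$, by Dodson \cite{Do} for $d=4$, and recently by Su and Zhao \cite{SZ} for $d=3$. Equations with combined terms were studied in \cite{TVZ,MXZ}. Miao, Zhao and Zheng \cite{MZZ} treated \eqref{CNLS} with $(\gamma,p)=(1,\frac43)$. Put
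\[
m=\tfrac14\|\nabla W\|_{L^2}^2,\qquad K(u)=\int_{\R^4}\big[|\nabla u|^2-|u|^4+|u|^{\frac{10}3}\big]dx .
\]
They proved scattering in $\K^+=\{E<m,\ K\ge0\}$, and finite time blowup for radial data in $\K^-=\{E<m,\ K<0\}$. The blowup proof is a virial argument, so it does not describe the singularity.

Formal and numerical work predicts that the typical collapse of a mass-supercritical Schr\"odinger equation is self-similar; see \cite{LPSS,SS,BCR}, and \cite{YRZ} for computations that include the energy-critical case. For \eqref{NLS}, a self-similar solution blowing up at $t=0$ has the form
\begin{equation}\label{UQ}
U_Q(t,x)=(2\tau)^{-\kappa/2}\,Q\Big(\frac{x}{\sqrt{2\tau}}\Big),\qquad \tau=-t,\quad\kappa=1+i\omega,\quad\omega\in\R,
\end{equation}
where
\begin{equation}\label{profile}
\Delta Q+i(\kappa Q+y\cdot\nabla Q)+|Q|^2Q=0 .
\end{equation}
One needs a solution that is regular at the origin and has no rapidly oscillating component at infinity. This is a nonlinear eigenvalue problem for $\omega$, with no known variational structure, and its solvability is a long-standing question.

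Near the mass-critical exponent there is a small parameter. In that regime profiles were constructed by Kopell and Landman \cite{KL}, Rottsch\"afer and Kaper \cite{RK}, and Bahri, Martel and Rapha\"el \cite{BMR}, and stable self-similar dynamics by Merle, Rapha\"el and Szeftel \cite{MRS}. Away from that regime, Donninger and Sch\"orkhuber \cite{DS} gave a computer-assisted proof for the 3D cubic equation. Dahne and Figueras \cite{DF}, following Plech\'a\v c and \v Sver\'ak \cite{PS}, gave such proofs for that equation and for a one-dimensional one. Li \cite{Li} showed that in the energy-subcritical range a profile generates blowup solutions of finite energy.

To our knowledge, no profile was known at the energy-critical exponent, in any dimension. The singularities constructed there are of other kinds, such as concentration of the ground state \cite{OP,Sch} or collapse on a sphere \cite{RS}. Our first result gives a profile in dimension four.

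\begin{thm}\label{thm:profile}
There exist $\omega\in(0,\frac32)$ and a radial, nowhere vanishing solution $Q\in C^\infty(\R^4)$ of \eqref{profile} such that, for large $|y|$,
\begin{equation}\label{tail}
Q(y)=\sqrt{2(1+\omega^2)}\;|y|^{-1-i\omega}\,G(|y|^{-2}),
\end{equation}
where $G$ is smooth up to $0$ and $G(0)=1$.
\end{thm}

The profile just fails to belong to $\dot H^1$. It nevertheless describes the blowup of $H^1$ solutions, also in the presence of the second nonlinearity.

\begin{thm}\label{thm:main}
Let $\gamma\in\R$, $1\le p<2$ and $E_0\in\R$. Let $x_1,\dots,x_\ell\in\R^4$ be distinct, and let $\chi_j\in C_c^\infty(\R^4;[0,1])$ have disjoint supports, with $\chi_j=1$ near $x_j$. Then there exist $T>0$, a function $u^*\in H^1$ and a solution $u\in C([-T,0);H^1)$ of \eqref{CNLS} with $E(u)=E_0$ such that
\begin{equation}\label{decomp}
u(t)-\sum_{j=1}^\ell\chi_j\,U_Q(t,\cdot-x_j)\longrightarrow u^*\quad\text{in }H^1\quad\text{as }t\uparrow0 .
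\end{equation}
Consequently
\begin{equation}\label{rate}
\lim_{t\uparrow0}\frac{\|\nabla u(t)\|_{L^2}^2}{\big|\log|t|\big|}=2\pi^2(1+\omega^2)^2\,\ell .
\end{equation}
If $\ell=1$, $x_1=0$ and $\chi_1$ is radial, then $u$ can be taken radial.
\end{thm}

\begin{cor}\label{cor:K}
Let $(\gamma,p)=(1,\frac43)$. At every energy level $E_0<m$, the region $\K^-$ contains radial data whose solution blows up at one point, and data whose solution blows up at any given finite set of points, in the manner \eqref{decomp}--\eqref{rate}.
\end{cor}

\begin{rem}
We do not prove that $\omega$ is unique, that these solutions are stable, or that all solutions in $\K^-$ behave in this way. The sign computation in Section 3 is specific to dimension four.
\end{rem}

We now describe the proof. For radial $Q$, put $\xi=|y|^2/2$ and
\[
Z=X+iY=\kappa+\frac{y\cdot\nabla Q}{Q}.
\]
At the energy-critical exponent, the energy identity for \eqref{profile} integrates exactly, to $|Z|^2+\xi|Q|^2=|\kappa|^2$. Identities of this type are classical for the profile equation, and are known to fix the size of the tail \cite{LPSS,SS,YRZ}. We use this one to eliminate $|Q|$, which leaves the planar system
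\begin{equation}\label{planar}
\xi Z'=-iqZ-\frac n2,\qquad q=Y+\xi-\omega,\qquad n=1+\omega^2-|Z|^2 .
\end{equation}
For each $\omega$ it has a distinguished solution $Z_\omega$ that vanishes at infinity. Define
\begin{equation}\label{J}
J(\omega)=\int_0^\infty|Z_\omega|^2\,d\xi-\omega(1+\omega^2).
\end{equation}
Up to a constant factor, $J$ is the mass flux out of the origin for the corresponding, possibly singular, profile. The function $J$ is continuous and $J(0)>0$. Hence Theorem \ref{thm:profile} follows from the intermediate value theorem and the next two propositions.

\begin{prop}\label{prop:zero}
If $J(\omega)=0$, then \eqref{profile} has a smooth, radial, nowhere vanishing solution satisfying \eqref{tail}.
\end{prop}

\begin{prop}\label{prop:sign}
We have $J(\frac32)<0$.
\end{prop}

To prove Proposition \ref{prop:sign}, we locate $Z_{3/2}(1)$ by comparison with an explicit rational function, and show that this position is incompatible with a nonnegative flux. Validating an explicit approximation is also the strategy of \cite{DS}. Here the computation is reduced to multiplying polynomials of degree six.

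To prove Theorem \ref{thm:main}, we build an approximate solution of arbitrarily high order and solve backward from the blowup time, as in Merle \cite{Me} and Bourgain and Wang \cite{BW}. Since $Q$ has no zeros, we can work with $\log u$, in which the term $|u|^pu$ is smooth. No knowledge of the location of the spectrum of the linearized operator is needed.

Section 2 collects the basic tools and proves Proposition \ref{prop:zero}. Section 3 proves Proposition \ref{prop:sign}. The approximate solution is constructed in Section 4, and Section 5 proves Theorem \ref{thm:main} and Corollary \ref{cor:K}.

\section{Basic estimates and the planar system}

\subsection{Basic tools}
Let $S(I)=L^\infty_t(I;L^2)\cap L^2_t(I;L^4)$. A solution of \eqref{CNLS} on $I$ is a function $u\in C(I;H^1)$ that satisfies the Duhamel formula and has $u,\nabla u\in S(I')$ for every compact $I'\subset I$. Such solutions conserve the energy \cite{TVZ}.

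\begin{lem}[Strichartz estimates, \cite{KT}]\label{lem:str}
Let $I=[t_0,0)$ and $w(t)=\int_t^0e^{i(t-s)\Delta}(f_1+f_2)(s)\,ds$. Then $w\in C(I;L^2)$ and
\[
\|w\|_{S(I)}\le C\big(\|f_1\|_{L^1_t(I;L^2)}+\|f_2\|_{L^2_t(I;L^{4/3})}\big),
\]
provided the right-hand side is finite. The constant is absolute.
\end{lem}

We also need a standard fact about irregular singular points. We include the proof because our coefficients are only smooth.

\begin{lem}\label{lem:irr}
Let $\mathsf A$ be a real antisymmetric matrix, and let $H(v,w;\theta)$ be smooth for $v\ge0$, where $\theta$ is a parameter. Suppose that
\begin{equation}\label{irr}
v^2w'=\mathsf Aw+vH(v,w;\theta)
\end{equation}
has a formal power series solution whose coefficients are polynomials in $\theta$. Then there is exactly one solution that is smooth on some interval $[0,v_0]$ and has this Taylor series.

Locally in $\theta$, one can choose $v_0$ uniformly, the solution is bounded in every $C^k[0,v_0]$, and $w(v)$ is continuous in $\theta$. If $H$ is affine in $w$ and polynomial in $\theta$, then $w$ and $\theta$ may be complex, and the dependence on $\theta$ is holomorphic.
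\end{lem}

\begin{proof}
Let $L$ be a Lipschitz constant of $H$ in $w$ near the constant term of the series, and let $w_N$ be the truncation at degree $N$. We look for $w=w_N+e$ with
\[
e(v)=\int_0^v e^{\mathsf A(\frac1s-\frac1v)}\Big[\frac{H(s,w_N+e)-H(s,w_N)}{s}+r_N(s)\Big]ds ,
\]
where $r_N=O(s^{N-1})$ comes from the error of $w_N$. The exponential is an isometry. So for $N\ge 2L+1$ and small $v_0$, the right-hand side is a contraction on a ball for the norm $\sup v^{-N}|e|$, locally uniformly in $\theta$. This gives a solution with the stated dependence on $\theta$.

The difference $d$ of two solutions satisfies $|d|'\le L|d|/v$. Hence $d=0$ if $d=O(v^N)$ with $N>L$. This proves uniqueness and shows that $w$ does not depend on $N$. Differentiating the equation gives $\pa_v^k(w-w_N)=O(v^{N-2k})$ for all $k$ and all large $N$, which proves the smoothness and the bounds.
\end{proof}

\subsection{The planar system}
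In real form, \eqref{planar} reads
\begin{equation}\label{real}
\xi X'=qY-\frac n2,\qquad \xi Y'=-qX .
\end{equation}
It follows that $\xi q'=\xi-qX$ and
\begin{equation}\label{nq}
\xi n'=Xn,\qquad (nq)'=n .
\end{equation}

\begin{lem}\label{lem:Z}
For each $\omega\in\R$, the system \eqref{planar} has a unique solution $Z_\omega$ on $(0,\infty)$ that extends smoothly in $1/\xi$ to $\xi=\infty$ and vanishes there. It satisfies $n>0$ and
\[
Z_\omega=\frac{i|\kappa|^2}{2\xi}+O(\xi^{-2})\quad\text{as }\xi\to\infty .
\]
The function $J$ is continuous, and
\begin{equation}\label{flux}
n(\xi)q(\xi)=J(\omega)+\int_0^\xi n(s)\,ds .
\end{equation}
\end{lem}

\begin{proof}
With $v=1/\xi$, the system becomes
\[
v^2\pa_vZ=iZ+v\big[i(Y-\omega)Z+\tfrac12n\big].
\]
There is a unique formal solution $\sum_{k\ge1}Z_kv^k$. Indeed, $Z_1=i|\kappa|^2/2$, and each later coefficient is a polynomial in $\omega$ and the real and imaginary parts of the preceding ones. Lemma \ref{lem:irr} gives $Z_\omega$ for large $\xi$. By \eqref{nq}, $n$ stays positive. Thus $|Z_\omega|<|\kappa|$, and the solution extends to $(0,\infty)$.

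For each $\xi$, the value $Z_\omega(\xi)$ is continuous in $\omega$, and $|Z_\omega|\le C/(1+\xi)$ locally uniformly in $\omega$. So $J$ is continuous. Finally, $nq-|\kappa|^2\xi$ has derivative $-|Z_\omega|^2$ and tends to $-\omega|\kappa|^2$ at infinity. This gives \eqref{flux}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:zero}]
Write $Z=Z_\omega$. By \eqref{nq}, there is a function $\phi$ on $(0,\infty)$, unique up to an imaginary constant, with
\[
2\xi\phi'=Z-\kappa,\qquad e^{2\re\phi}=n/\xi .
\]
Put $Q(y)=e^{\phi(|y|^2/2)}$. For $y\neq0$, the left-hand side of \eqref{profile}, multiplied by $2\xi/Q$, equals
\[
2\xi Z'+(Z-\kappa)(Z+\bar\kappa)+2i\xi Z+2n .
\]
Since $Z^2-|\kappa|^2=2iYZ-n$, this is $2\xi Z'+2iqZ+n=0$. Moreover, $\phi+\frac\kappa2\log\xi$ is smooth in $1/\xi$ at infinity, and $n\to|\kappa|^2$. So \eqref{tail} holds for a suitable choice of the constant.

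It remains to study the origin. Since $J(\omega)=0$, we have $\omega>0$ by \eqref{J}, and $q>0$ by \eqref{flux}. Let $\xi_0=\min(\omega,\frac12)$. For $\xi\le\xi_0$ we have $Y>\omega-\xi\ge0$, hence $X^2\le1+2\omega\xi$ and $|X|\le1+\omega\xi$. By \eqref{nq},
\[
n(\xi)\ge c\xi,\qquad n(s)\le Cn(\xi)\,\xi/s\qquad(0<s\le\xi\le\xi_0).
\]
Splitting the integral in \eqref{flux} at $s=\xi^2$, we obtain
\[
q(\xi)\le\frac{C\xi^2}{n(\xi)}+C\xi\log\frac1\xi\le C\xi^{1/2}.
\]
Therefore $Y\to\omega$ as $\xi\to0$, and
\begin{equation}\label{Xeq}
\xi X'=-\tfrac12n+O(\xi^{1/2}).
\end{equation}

As $X$ is bounded, \eqref{Xeq} shows that $\int_0^{\xi_0}n\,d\xi/\xi<\infty$ and that $X(0+)$ exists. Then $n(0+)$ exists and must be zero, so $X(0+)=\pm1$. The value $-1$ would make $n$ unbounded, by \eqref{nq}. Hence $X(0+)=1$ and $n=O(\xi^{1/2})$. Now \eqref{Xeq} gives $X-1=O(\xi^{1/2})$. Since $\xi(\log(n/\xi))'=X-1$, the function $|Q|^2=n/\xi$ has a finite positive limit at the origin.

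Thus $Q$ and $|y||\nabla Q|=|Z-\kappa||Q|$ are bounded near $0$. It follows that \eqref{profile} holds on $\R^4$ in the sense of distributions. By elliptic regularity $Q$ is smooth, and $Q(0)\ne0$.
\end{proof}

\section{Sign of the shooting function}

In this section $\omega=\frac32$ and $Z=Z_{3/2}$, so that $X^2+Y^2+n=\frac{13}4$.

\subsection{A consequence of nonnegative flux}

\begin{lem}\label{lem:barrier}
If $J(\frac32)\ge0$ and $n(1)\ge1.7$, then $Y(1)\ge\frac{19}{18}$.
\end{lem}

\begin{proof}
Define $\ep\ge0$ by $1+\ep=\max\{1,\sup_{0<\xi\le1}(X+\xi/3)\}$. By \eqref{nq},
\begin{equation}\label{nlow}
n(s)\ge n(\xi)\Big(\frac s\xi\Big)^{1+\ep}\Big(1+\frac{\xi-s}3\Big)\qquad(0<s\le\xi\le1).
\end{equation}
Insert this in \eqref{flux} and use convexity in $\ep$. For $\xi\le1$ we get
\[
q(\xi)\ge\frac\xi{2+\ep}+\frac{\xi^2}{3(2+\ep)(3+\ep)}\ge\frac\xi2+\frac{\xi^2}{18}-0.3\,\ep\xi .
\]
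Hence
\begin{equation}\label{Ylow}
Y\ge Y_0-0.3\,\ep\xi,\qquad Y_0=\frac32-\frac\xi2+\frac{\xi^2}{18}\in\Big[1,\frac32\Big].
\end{equation}
Since $Y_0(1)=\frac{19}{18}$, it suffices to prove that $\ep=0$.

Suppose that $\ep>0$. By \eqref{Ylow}, $\limsup_{\xi\to0}X\le1$, so the supremum is attained at some $\xi\in(0,1]$. At this point,
\[
X^2\ge\Big(1-\frac\xi3\Big)^2+\ep\Big(2-\frac{2\xi}3\Big),\qquad Y^2\ge Y_0^2-0.9\,\ep\xi .
\]
By \eqref{nlow}, $n(\xi)\ge g\,\xi^{1+\ep}$, where $g=\frac{17}{30}(4-\xi)\le2.27$. We have $\xi^{1+\ep}\ge\xi-\ep\xi\log\frac1\xi$ and, by concavity, $\xi\log\frac1\xi\le e^{-1/2}-\frac\xi2$. Therefore
\[
n(\xi)\ge g\xi-\ep(1.4-1.1\,\xi).
\]
Adding the three lower bounds gives
\[
X^2+Y^2+n\ge\frac{13}4+\xi\Big(\frac1{10}-\frac{7\xi}{180}-\frac{\xi^2}{18}+\frac{\xi^3}{324}\Big)+\ep\Big(\frac35-\frac{7\xi}{15}\Big).
\]
Both brackets are positive on $[0,1]$, which is a contradiction.
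\end{proof}

\subsection{An explicit approximation}
For $\xi\ge1$ put
\[
z=\frac{5-\xi}{\xi+3}\in(-1,1],\qquad \zeta=\frac{1+z}2=\frac4{\xi+3}.
\]
All decimal coefficients below are exact. Let
\begin{align*}
A&=0.350+0.333z+0.022z^2-0.078z^3+0.015z^5,\\
B&=0.632+0.086z-0.131z^2-0.015z^3+0.023z^4-0.004z^5,
\end{align*}
and define
\[
\widetilde Z=\zeta(a+ib),\qquad a=\zeta A,\qquad b=\tfrac{13}{32}+\zeta B .
\]
Explicitly,
\begin{align*}
a&=0.175+0.3415z+0.1775z^2-0.028z^3-0.039z^4+0.0075z^5+0.0075z^6,\\
b&=0.72225+0.359z-0.0225z^2-0.073z^3+0.004z^4+0.0095z^5-0.002z^6 .
\end{align*}
Let $\widetilde q$ and $\widetilde n$ be defined from $\widetilde Z$ as in \eqref{planar}.

\begin{lem}\label{lem:res}
For $\xi\ge1$ we have, with $\delta=0.0064$,
\[
|\widetilde Z|\le\frac{2.9}{\xi+1},\qquad \Big|\xi\widetilde Z'+i\widetilde q\widetilde Z+\frac{\widetilde n}2\Big|\le\delta\zeta .
\]
\end{lem}

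\begin{proof}
On $[-1,1]$ we have $|0.333z-0.078z^3|\le0.255$ and $0<0.632-0.131z^2+0.023z^4\le0.632$. Hence $|A|\le0.642$, $|B|\le0.737$ and $|A+iB|\le1$. It follows that
\[
(\xi+1)|\widetilde Z|\le(4-2\zeta)\big(\tfrac{13}{32}+\zeta\big)\le2\big(\tfrac{77}{64}\big)^2<2.9 .
\]

Next, $\xi\pa_\xi=-\frac14(5-3z)\zeta\,\pa_z$ and $(\xi-\frac32)\zeta=\frac14(7-9z)$. So the residual equals $\zeta(R_1+iR_2)$, where
\begin{align*}
R_1&=-\frac{5-3z}4\,\pa_z(\zeta a)+\frac{117}{64}-\frac{7-9z}4\,B-\frac\zeta2(a^2+3b^2),\\
R_2&=-\frac{5-3z}4\,\pa_z(\zeta b)+\frac{7-9z}4\,A+\zeta ab .
\end{align*}
These are polynomials of degree $13$. The table lists their coefficients in the basis $z^k$ and in the Chebyshev basis $T_k(z)$. Each entry differs from the exact value by at most $\frac12$.
\[
\begin{array}{l|rrrrrrr}
k&0&1&2&3&4&5&6\\\hline
10^6R_1,\ z^k&422&-1265&-4097&13560&22196&-28070&-19967\\
10^6R_2,\ z^k&-84&-1973&-1146&14013&8111&-18726&-9749\\
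10^5R_1,\ T_k&29&-120&-57&-92&-110&-26&-66\\
10^5R_2,\ T_k&-9&-85&-17&-99&-36&-75&-18\\[6pt]
k&7&8&9&10&11&12&13\\\hline
10^6R_1,\ z^k&13549&-637&-5&52&77&-17&-17\\
10^6R_2,\ z^k&5199&2384&-1163&-326&118&21&-8\\
10^5R_1,\ T_k&21&0&0&0&0&0&0\\
10^5R_2,\ T_k&5&1&0&0&0&0&0
\end{array}
\]
The Chebyshev coefficients come from $z^k=2^{-k}\sum_{j=0}^k\binom kjT_{|k-2j|}(z)$. Since $|T_k|\le1$ on $[-1,1]$, we get $10^5|R_1|\le521+7$ and $10^5|R_2|\le345+7$. Finally, $528^2+352^2<640^2$.
\end{proof}

\begin{lem}\label{lem:encl}
We have $|Z(1)-(0.642+0.99725\,i)|\le0.052$.
\end{lem}

\begin{proof}
The vector field in \eqref{real} is quadratic in $(X,Y)$. Its Jacobian is
\[
\begin{pmatrix}X&q+2Y\\-q&-X\end{pmatrix},
\]
whose symmetric part has norm $|Z|$. The difference of the field at two points is the Jacobian at their midpoint applied to their difference. So $e=|Z-\widetilde Z|$ satisfies, almost everywhere on $[1,\infty)$,
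\[
-\xi e'\le\big(|\widetilde Z|+\tfrac12e\big)e+\delta\zeta .
\]

Both $Z$ and $\widetilde Z$ are $\frac{13i}{8\xi}+O(\xi^{-2})$. Thus $(\xi+1)e\le\frac15$ on $[\xi_1,\infty)$ for large $\xi_1$. On any such interval with $\xi_1\ge1$, Lemma \ref{lem:res} gives $-\xi e'\le\frac3{\xi+1}e+\delta\zeta$. Hence
\[
-\frac d{d\xi}\Big[\frac{\xi^3e}{(\xi+1)^3}\Big]\le\frac{4\delta\,\xi^2}{(\xi+1)^3(\xi+3)}\le\frac{4\delta}{(\xi+3)^2}.
\]
Integrating from infinity, we find
\begin{equation}\label{ebound}
e(\xi)\le\frac{4\delta(\xi+1)^3}{\xi^3(\xi+3)}\qquad(\xi\ge\xi_1).
\end{equation}
Since $(\xi+1)^4\le4\xi^3(\xi+3)$ for $\xi\ge1$, this gives $(\xi+1)e\le16\delta<\frac15$. By continuity, \eqref{ebound} holds down to $\xi=1$. So $e(1)\le8\delta<0.052$, and $\widetilde Z(1)=0.642+0.99725\,i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sign}]
Lemma \ref{lem:encl} gives $Y(1)<1.05<\frac{19}{18}$ and $|Z(1)|<1.187+0.052<1.24$. Hence $n(1)>3.25-1.24^2>1.7$. By Lemma \ref{lem:barrier}, $J(\frac32)\ge0$ is impossible.
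\end{proof}

This completes the proof of Theorem \ref{thm:profile}. From now on $\omega$ and $Q$ are fixed as in that theorem.

\section{Approximate solutions}

Recall that $\tau=-t$. If $U=e^\Psi$, then
\[
i\pa_tU+\Delta U+|U|^2U-\gamma|U|^pU=U\,\cN(\Psi),
\]
where
\[
\cN(\Psi)=-i\pa_\tau\Psi+\Delta\Psi+\nabla\Psi\cdot\nabla\Psi+e^{2\re\Psi}-\gamma e^{p\re\Psi}.
\]
The dot product is bilinear, without conjugation. Put
\[
\eta=\frac{|x|^2}4,\qquad \varrho=\tau+\eta,\qquad v=\frac\tau\varrho\in(0,1].
\]
A smooth radial function is a smooth function of $|y|^2$. So Theorem \ref{thm:profile} gives
\begin{equation}\label{Psi0}
U_Q=e^{\Psi_0},\qquad\Psi_0=-\frac\kappa2\log\varrho+g_0(v),\qquad g_0\in C^\infty[0,1].
\end{equation}

\subsection{The linear problem}
For $\lambda\in\R$, let $\cV^\lambda$ be the space of finite sums of functions $\varrho^\lambda(\log\varrho)^jg(v)$, with $j\ge0$ an integer and $g\in C^\infty([0,1];\C)$. On radial functions, $\Delta=\eta\pa_\eta^2+2\pa_\eta$ and $\nabla f\cdot\nabla h=\eta\,\pa_\eta f\,\pa_\eta h$. Also
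\begin{equation}\label{der}
\pa_\eta(\varrho^\sigma g)=\varrho^{\sigma-1}(\sigma g-vg'),\qquad
\pa_\tau(\varrho^\sigma g)=\varrho^{\sigma-1}\big(\sigma g+(1-v)g'\big).
\end{equation}
Hence $\cV^\lambda\cV^\mu\subset\cV^{\lambda+\mu}$ and $\nabla\cV^\lambda\cdot\nabla\cV^\mu\subset\cV^{\lambda+\mu-1}$. The linearized operator
\[
\cL\psi=-i\pa_\tau\psi+\Delta\psi+2\nabla\Psi_0\cdot\nabla\psi+2e^{2\re\Psi_0}\re\psi
\]
maps $\cV^\lambda$ to $\cV^{\lambda-1}$.

\begin{prop}\label{prop:linear}
For every $\lambda\in\R$, the map $\cL:\cV^\lambda\to\cV^{\lambda-1}$ is onto.
\end{prop}

\begin{proof}
Identify $\C$ with $\R^2$, so that multiplication by $i$ becomes a real antisymmetric matrix $\mathsf J$, and then complexify. For $\sigma\in\C$, \eqref{der} gives $\cL(\varrho^\sigma g)=\varrho^{\sigma-1}L_\sigma g$, where
\[
L_\sigma g=(1-v)(v^2g''-\mathsf Jg')-2vg'+v(1-v)\mathsf a\,g'+\mathsf b\,g .
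\]
The matrices $\mathsf a,\mathsf b$ are smooth in $v\in[0,1]$, polynomial in $\sigma$, and real for real $\sigma$. Fix $f\in C^\infty([0,1];\R^2)$ and consider the equation $L_\sigma g=f$.

Near $v=0$, the equation determines the Taylor series of $g$ from $g(0)$. The vector $(g,vg')$ solves a system \eqref{irr} with $\mathsf A=\operatorname{diag}(0,\mathsf J)$. By Lemma \ref{lem:irr}, for each value of $g(0)$ there is a unique smooth solution on $[0,1)$, and it is entire in $\sigma$.

Near $v=1$, put $s=1-v$. The equation takes the form $sg_{ss}+2g_s=h$, where $h=s\,\mathsf a_1g_s+\mathsf b_1g+f_1$ has smooth coefficients. For smooth $g$, this is equivalent to the Volterra equation $g_s(s)=\int_0^1\theta\,h(\theta s)\,d\theta$. By iteration, for each value of $g(1)$ there is a unique smooth solution on $(0,1]$, and it is entire in $\sigma$.

Matching $g$ and $g'$ at $v=\frac12$ gives four linear equations for $g(0),g(1)\in\C^2$. Their determinant $D(\sigma)$ is entire, and it vanishes exactly when $L_\sigma$ has a nontrivial kernel in $C^\infty[0,1]$.

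We claim that $D\not\equiv0$. Let $\sigma<-\frac12$ be real and suppose $D(\sigma)=0$. Then $L_\sigma$ has a nonzero $\R^2$-valued null function $g$, which we view as complex-valued again. The function $H=U_Q\,\varrho^\sigma g(v)$ belongs to $C^1((-\infty,0);H^2)$ and solves
\[
i\pa_tH+\Delta H+2|U_Q|^2H+U_Q^2\overline H=0 .
\]
Therefore
\[
\Big|\frac d{d\tau}\|H\|_{L^2}^2\Big|\le2\|U_Q\|_{L^\infty}^2\|H\|_{L^2}^2=\frac{\|Q\|_{L^\infty}^2}{\tau}\|H\|_{L^2}^2 .
\]
By scaling, $\|H\|_{L^2}^2=c\,\tau^{2\sigma+1}$ with $c>0$. Hence $|2\sigma+1|\le\|Q\|_{L^\infty}^2$, which fails for very negative $\sigma$. This proves the claim.

Thus $g_\sigma=L_\sigma^{-1}f$ is meromorphic in $\sigma$ with values in each $C^k[0,1]$, and it is real for real $\sigma$. Let $\psi$ be $j!$ times the coefficient of $(\sigma-\lambda)^j$ in the Laurent expansion of $\varrho^\sigma g_\sigma$ at $\lambda$. Then $\psi\in\cV^\lambda$. Since $\cL(\varrho^\sigma g_\sigma)=\varrho^{\sigma-1}f$, we have $\cL\psi=\varrho^{\lambda-1}(\log\varrho)^jf$.
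\end{proof}

\subsection{The nonlinear problem}
Fix $x_j$ and $\chi_j$ as in Theorem \ref{thm:main}. Let $\Theta\in C^\infty(\R^4;\C)$ be any function equal to $-|x|$ for large $|x|$.

\begin{prop}\label{prop:approx}
For every integer $N\ge1$ there is a function $U\in C^1([-1,0);H^2)$ with the following properties.
\begin{enumerate}
\item The error $\mathcal E=i\pa_tU+\Delta U+|U|^2U-\gamma|U|^pU$ satisfies $\|\mathcal E(t)\|_{H^1}\le C_N\tau^N$.
\item There is a constant $C_0$, depending only on $Q$, such that for all sufficiently small $\tau$ (depending on $U$),
\[
\tau^{1/2}\|U(t)\|_{L^\infty}+\tau\|\nabla U(t)\|_{L^\infty}\le C_0 .
\]
\item $U(t)-\sum_j\chi_jU_Q(t,\cdot-x_j)$ converges in $H^1$ as $t\uparrow0$.
\item Let $\Gamma$ be a compact set disjoint from the supports of the $\chi_j$. Then $U(t)\to e^\Theta$ and $\nabla U(t)\to\nabla e^\Theta$ uniformly on $\Gamma$. Changing $\Theta$ on $\Gamma$ does not change $U$ outside $\Gamma$.
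\end{enumerate}
If $\ell=1$, $x_1=0$, and $\chi_1,\Theta$ are radial, then $U$ is radial.
\end{prop}

\begin{proof}
Put $\varrho_*=\min\{1,\tau+\frac14\min_j|x-x_j|^2\}$. Let $\cC^\mu$ be the class of smooth functions on $\{0<\tau\le1\}\times\R^4$ such that
\[
|\pa_\tau^k\pa_x^\alpha f|\le C_{k,\alpha}\,\varrho_*^{\,\mu-k-|\alpha|/2}\qquad\text{for all }k,\alpha .
\]
We have $\cC^\mu\cC^{\mu'}\subset\cC^{\mu+\mu'}$ and $\tau\in\cC^1$, and $\cC^0$ is stable under composition with smooth functions. After translation to $x_j$ and multiplication by $\chi_j$, a function in $\cV^\lambda$ belongs to $\cC^\mu$ for every $\mu<\lambda$. If it contains no logarithm, it belongs to $\cC^\lambda$.

\emph{Step 1: expansion near a singular point.} Let $\nu=1-\frac p2>0$. By \eqref{Psi0}, $e^{2\re\Psi_0}\in\cV^{-1}$ and $e^{p\re\Psi_0}\in\cV^{\nu-1}$. Since $U_Q$ solves \eqref{NLS},
\[
\cN(\Psi_0+\psi)=\cL\psi+\nabla\psi\cdot\nabla\psi+e^{2\re\Psi_0}\big(e^{2\re\psi}-1-2\re\psi\big)-\gamma e^{p\re\Psi_0}e^{p\re\psi}.
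\]
Choose an integer $M$ with $M\nu\ge N+2$, and take $\psi=\psi_1+\dots+\psi_M$ with $\psi_k\in\cV^{k\nu}$. Expand the exponentials up to order $2M$. For $k\le M$, the component in $\cV^{k\nu-1}$ is $\cL\psi_k$ plus an expression in $\psi_1,\dots,\psi_{k-1}$. By Proposition \ref{prop:linear}, we can choose the $\psi_k$ successively so that these components vanish.

The remaining terms either lie in $\cV^{k\nu-1}$ with $k>M$ or are Taylor remainders. Locally $\psi$ obeys the bounds of $\cC^{\nu/2}$. So all remaining terms obey, locally, the bounds of $\cC^{M\nu-1}\subset\cC^{N+1}$.

\emph{Step 2: gluing.} Define
\[
\Psi^{(0)}=\sum_j\chi_j(x)\,(\Psi_0+\psi)(\tau,x-x_j)+\Big(1-\sum_j\chi_j\Big)\Theta .
\]
Away from the points $x_j$, all derivatives of $\Psi^{(0)}$ of positive order are bounded uniformly in $\tau$, and $\re\Psi^{(0)}$ is bounded above. Hence $\cN(\Psi^{(0)})\in\cC^{N+1}$, and $\Psi=\Psi^{(0)}$ satisfies
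\begin{equation}\label{coef}
\nabla\Psi\in\cC^{-1/2},\qquad e^{2\re\Psi},\ e^{p\re\Psi}\in\cC^{-1}.
\end{equation}

\emph{Step 3: vanishing in time.} Suppose that $k<N$, that $\Psi=\Psi^{(k)}$ satisfies \eqref{coef}, and that $\cN(\Psi)=\tau^ke_k$ with $e_k\in\cC^{N+1-k}$. Put
\[
d=-\frac{i\,\tau^{k+1}}{k+1}\,e_k\in\cC^{N+2},\qquad\Psi^{(k+1)}=\Psi+d .
\]
Then \eqref{coef} persists, and
\begin{align*}
\cN(\Psi+d)={}&-\frac{\tau^{k+1}}{k+1}\pa_\tau e_k+\Delta d+(2\nabla\Psi+\nabla d)\cdot\nabla d\\
&+e^{2\re\Psi}(e^{2\re d}-1)-\gamma e^{p\re\Psi}(e^{p\re d}-1)
\end{align*}
belongs to $\tau^{k+1}\cC^{N-k}$. After $N$ steps, $\cN(\Psi^{(N)})=\tau^Ne_N$ with $e_N\in\cC^1$. We set $U=e^{\Psi^{(N)}}$.

\emph{Step 4: verification.} We have
\[
|U|\le C_N\varrho_*^{-1/2}e^{-|x|},\qquad|\nabla U|\le C_N\varrho_*^{-1}e^{-|x|},
\]
and similar bounds for higher derivatives. Since $\mathcal E=\tau^NUe_N$, this gives (1). It also shows that the region $\varrho_*\ge\tau^{1/2}$ contributes $o(1)$ to the left-hand side of (2) as $\tau\to0$.

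Near $x_j$ we have $U=U_Q(t,x-x_j)e^{f}$, where $f$ obeys the bounds of $\cC^{\nu/2}$. In the region $\varrho_*\le\tau^{1/2}$, both $f$ and $\tau^{1/2}\nabla f$ tend to zero uniformly. So (2) holds with $C_0=1+\|Q\|_{L^\infty}+\|\nabla Q\|_{L^\infty}$.

The same representation bounds the difference in (3), and its gradient, by $C|x-x_j|^{\nu-2}$ near $x_j$. This function is square integrable near $x_j$. Away from the points $x_j$, the difference and its gradient have bounded time derivatives and decay like $e^{-|x|}$. So (3) follows by dominated convergence.

Finally, each correction $d$ contains a factor $\tau$, and its value at a point depends only on the derivatives of $\Psi^{(0)}$ at that point. This gives (4). All steps preserve radial symmetry.
\end{proof}

\section{Self-similar blowup}

\subsection{Construction of the solution}
Let $F(u)=|u|^2u-\gamma|u|^pu$, and let $U$ be given by Proposition \ref{prop:approx}, with $N$ to be chosen. We look for $u=U+w$, where $w$ is a fixed point of
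\[
\Phi w(t)=-i\int_t^0e^{i(t-s)\Delta}\big[F(U+w)-F(U)+\mathcal E\big](s)\,ds .
\]
For $T\le1$ and $I_\tau=[-\tau,0)$, define
\[
\|w\|_0=\sup_{0<\tau\le T}\tau^{-N-\frac12}\|w\|_{S(I_\tau)},\qquad
\|w\|_1=\sup_{0<\tau\le T}\tau^{-N}\|\nabla w\|_{S(I_\tau)} .
\]
The set $\mathcal B=\{w:\|w\|_0\le1,\ \|w\|_1\le1\}$ is complete for the distance given by $\|\cdot\|_0$. We take $T$ so small that property (2) holds for $\tau\le T$. Below, $C$ depends only on $Q$, $\gamma$ and $p$.

Since $1\le p<2$, we have $|DF(u)|\le C(1+|u|^2)$ and $|DF(u)-DF(u')|\le C(1+|u|+|u'|)|u-u'|$. With property (2), this gives
\begin{align*}
|F(U+w)-F(U+w')|&\le C\big(\tau^{-1}+|w|^2+|w'|^2\big)|w-w'|,\\
\big|\nabla\big(F(U+w)-F(U)\big)\big|&\le C\big(\tau^{-1}+|w|^2\big)|\nabla w|+C\tau^{-\frac32}|w|+C\tau^{-1}|w|^2 .
\end{align*}
For $w\in\mathcal B$, the Sobolev inequality gives $\|w\|_{L^\infty(I_\tau;L^4)}\le C\tau^N$.

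We estimate the cubic terms in $L^2_tL^{4/3}_x$, using
\[
\big\||w|^2h\big\|_{L^2(I_\tau;L^{4/3})}\le\|w\|_{L^\infty(I_\tau;L^4)}^2\|h\|_{L^2(I_\tau;L^4)}\le C\tau^{2N}\|h\|_{S(I_\tau)} .
\]
All other terms are estimated in $L^1_tL^2_x$. Each linear term gains a factor $1/N$, because $\int_0^\tau s^{\mu-1}ds\le\tau^\mu/N$ for $\mu\ge N$. The quadratic term contributes $C\tau^{2N}$, and $\mathcal E$ contributes $C_N\tau^{N+1}$. By Lemma \ref{lem:str}, for $w,w'\in\mathcal B$,
\begin{align*}
\|\Phi w\|_0+\|\Phi w\|_1&\le\frac CN+C_NT^{1/2},\\
\|\Phi w-\Phi w'\|_0&\le\Big(\frac CN+CT^{2N}\Big)\|w-w'\|_0 .
\end{align*}

We first fix $N\ge4C$, which does not depend on $\Theta$, and then take $T$ small. Then $\Phi$ is a contraction on $\mathcal B$. Its fixed point gives a solution $u=U+w\in C([-T,0);H^1)$ of \eqref{CNLS} with
\begin{equation}\label{wsmall}
\|u(t)-U(t)\|_{H^1}\le2|t|^N .
\end{equation}
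If $U$ is radial, so is $u$.

\subsection{Asymptotics and energy}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The decomposition \eqref{decomp} follows from \eqref{wsmall} and Proposition \ref{prop:approx}(3). By \eqref{tail},
\[
|\nabla Q|^2=2|\kappa|^4|y|^{-4}+O(|y|^{-6}).
\]
The unit sphere of $\R^4$ has measure $2\pi^2$. So, for fixed $r>0$,
\[
\int_{|x|\le r}|\nabla U_Q|^2dx=\int_{|y|\le r/\sqrt{2\tau}}|\nabla Q|^2dy=2\pi^2|\kappa|^4|\log\tau|+O(1).
\]
On compact sets away from the origin, $U_Q$ and $\nabla U_Q$ are bounded. Together with \eqref{decomp}, this proves \eqref{rate}.

It remains to prescribe the energy. Denote by $u_\Theta$ the solution constructed from $\Theta$. Since $\|U(t)\|_{H^1}$ grows only logarithmically, \eqref{wsmall} and the conservation of energy give
\[
E(u_\Theta)=\lim_{t\uparrow0}E(U(t)).
\]
Take a radial $\Theta$, and a nonzero radial $\beta\in C_c^\infty(\R^4;[0,\infty))$ whose support is disjoint from those of the $\chi_j$. By Proposition \ref{prop:approx}(4), for every $\theta\in\C$,
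\[
E(u_{\Theta+\theta\beta})-E(u_\Theta)=E(e^{\Theta+\theta\beta})-E(e^\Theta).
\]
The right-hand side is continuous in $\theta$. As $\theta\to i\infty$, it tends to $+\infty$, because the kinetic energy diverges and the other terms are unchanged.

As $\theta\to+\infty$ along the real axis, it tends to $-\infty$. Indeed, let $\beta_0=\max\beta$. The positive terms are $O(e^{(p+2)\beta_0\theta})$, while the quartic integral is at least $c_\ep e^{(4-\ep)\beta_0\theta}$ for every $\ep>0$. Hence $E(u_{\Theta+\theta\beta})=E_0$ for some $\theta$. In the radial case this choice keeps the solution radial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:K}]
For $(\gamma,p)=(1,\frac43)$ we have
\[
K(u)=4E(u)-\|\nabla u\|_{L^2}^2-\tfrac15\|u\|_{L^{10/3}}^{10/3}.
\]
Let $u$ be given by Theorem \ref{thm:main} with $E_0<m$. By \eqref{rate}, $K(u(t))<0$ for $t$ close to $0$. For any such $t$, the datum $u(t)$ belongs to $\K^-$.
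\end{proof}

\end{document}
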